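\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\title{Local Proposals and Stability of Particle Gibbs Samplers\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Particle Gibbs samplers draw the $n$ latent states of a hidden Markov model from their posterior
distribution. Blocking and backward sampling make them stable in $n$ under strong mixing, but the
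standard samplers need a number of particles that is exponential in the dimension $d$ of the state.
\citet{FT} proposed to scatter the particles around the current trajectory, and conjectured that
with backward sampling $O(d)$ sweeps then suffice, whatever the value of $n$. We prove this, up to
logarithmic factors in $d$, for smooth strongly log-concave posteriors and any number $N\ge2$ of
particles. From an explicit cold start, the law of any fixed stretch of states converges in
$\tilde O(d)$ sweeps, and neither the step size nor the bound involves $n$. Convergence of the whole
trajectory costs only further logarithmic factors in $n$. For the gradient sampler of \citet{CF},
under an additional smoothness condition, $\tilde O(\sqrt d)$ sweeps suffice. From a warm start a
logarithmic Sobolev inequality can replace log-concavity, and the bounds become $\tilde O(\kappa d)$
and $\tilde O(\kappa\sqrt d)$, where $\kappa$ is the condition number. These two rates are optimal up
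to logarithms.
\end{abstract}

\section{Introduction}

Consider a hidden Markov model (HMM) with latent states $X_1,\dots,X_n$ in $\R^d$, and fix the
observations $y_{1:n}$. Bayesian inference calls for samples from the \emph{joint smoothing
distribution} (JSD) $\phi$, the law of $X_{1:n}$ given $y_{1:n}$. The \emph{particle Gibbs} (PG)
sampler of \citet{ADH} produces them by running a particle filter with $N$ particles, one of which is
pinned to the current trajectory. One sweep costs $O(Nn)$ evaluations of the model densities.

The dependence on $n$ is well understood under strong mixing, that is, when the densities of the model
are bounded above and below. The basic sampler is stable if $N$ grows linearly with $n$
\citep{LDM,ALV}. \citet{SLM} asked for a stable sampler whose cost is linear in $n$, and obtained one by
blocking. The backward sampling of \citet{Wh} achieves the same: improving on \citet{LSV},
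\citet{KLSV} proved that it mixes in $O(\log n)$ sweeps once $N$ exceeds a threshold determined by the
strong mixing constants.

These constants typically deteriorate exponentially with $d$, and so do the algorithms. \citet{FT}
showed that PG freezes, with or without backward sampling, unless $N$ is exponential in $d$. Following
\citet{SN}, they proposed to generate the particles by small random-walk moves from the current
trajectory. For models with independent and identically distributed coordinates, they proved that
acceptance rates and expected squared jumps have non-degenerate limits as $d\to\infty$. They verified
that the limiting acceptance rates are stable in $n$ when the states are independent over time, and
without that restriction for a variant whose cost is quadratic in $N$. They conjectured that
independence over time is unnecessary, so that with backward sampling $O(d)$ sweeps control the
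fixed-dimensional marginals of $\phi$ for every $n$. \citet{CF} added gradient information to the
proposals. To our knowledge, no mixing time bound in terms of $n$ and $d$ is available for either
sampler on a model with dependence over time.

The question is therefore whether a PG sampler can be provably stable in $n$ and of polynomial cost in
$d$ at the same time. We show that both of these samplers are, even with two particles.

\subsection{Summary of main results and related work}

Let $\kappa$ be the condition number of the JSD. It does not grow with $n$ or $d$ for, say, stable linear
Gaussian dynamics with smooth log-concave observation densities. When the local gradients have their
natural size $O(\sqrt d)$, our bounds on the number of sweeps are as follows, up to logarithmic factors.
\begin{center}
\begin{tabular}{lcc}
 & random walk & gradient\\ \hline
cold start, strongly log-concave JSD (Theorem~\ref{thm:cold}) & $\kappa^6d$ & $\kappa^{7/2}\sqrt d$\\
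warm start, log-Sobolev inequality (Theorem~\ref{thm:warm}) & $\kappa d$ & $\kappa\sqrt d$\\
lower bound, warm start, any step size (Proposition~\ref{prop:lower}) & $\kappa d$ & $\kappa\sqrt d$
\end{tabular}
\end{center}
The first row contains no dependence on $n$ at all if one asks for the law of a fixed number of
consecutive states. For the whole trajectory, $n$ enters only through logarithms. The warm-start rates
match those known for a \emph{single} vector in $\R^d$ under random-walk Metropolis \citep{ALPW} and the
Metropolis-adjusted Langevin algorithm (MALA) \citep{WSC}. Those two results, applied to the whole
trajectory, would have $nd$ in place of $d$.

The analyses of blocking and backward sampling cited above use contractive couplings. We use relative
entropy instead. Following \citet{CS}, a sweep is viewed as two steps: draw a noisy copy $U$ of the
trajectory, then run a PG step that targets the law of the trajectory given $U$. If the second step were
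exact, the random-walk sampler would be the proximal sampler of \citet{LST}, whose entropy contraction is
due to \citet{CCSW}. The second step is far from exact, since it retains a fraction of the current
states. Our main observation is that it can nevertheless be simulated \emph{without reading} a random set
of states of positive density, chosen independently of the trajectory. This removes a fixed fraction of
the conditional relative entropy, uniformly in $n$, $d$ and $N$.

Several tools come from elsewhere. Comparison with erasure channels is a standard device in information
theory \citep{PW}, and tracing which variables an update reads resembles the information percolation of
\citet{LuS}. Lemma~\ref{lem:shearer} adapts the approximate tensorisation arguments of \citet{CMT} and
\citet{Ma}. The random-walk case of our lower bound is essentially due to \citet{PZ}. Under
log-concavity, dimension-free bounds are known for Gibbs and Metropolis-within-Gibbs samplers
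\citep{ALZ,SZ}. They concern updates of one block given all the others and do not apply to PG, and we
do not claim that PG outperforms those samplers.

Section~\ref{sec:model} defines the model and the samplers, and Section~\ref{sec:main} states the
results. Section~\ref{sec:entropy} proves the entropy contraction on which they rest. The appendices
verify its hypothesis from warm and cold starts, and contain the remaining proofs.

\section{Local Proposals and Particle Gibbs}\label{sec:model}

\subsection{Hidden Markov models}

Let $I=\{1,\dots,n\}$. With transition densities $m_t$ and observation densities $g_t$, the JSD has
density
\[
\phi(x)\propto e^{-V(x)},\qquad V(x)=\sum_{t\in I}V_t(x_{t-1},x_t),\qquad
V_t(x_{t-1},x_t)=-\log m_t(x_{t-1},x_t)-\log g_t(x_t,y_t),
\]
where $V_1$ depends on $x_1$ only. Except in Proposition~\ref{prop:data}, the $V_t$ may be arbitrary
functions of two consecutive states. Terms with a time index outside $I$ are omitted. We write
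$\partial_1,\partial_2$ for the gradients, and $\Delta_1,\Delta_2$ for the Laplacians, in the two
arguments of $V_t$. Thus $\nabla V_t=(\partial_1V_t,\partial_2V_t)$, and the gradient of $V$ in $x_t$ is
$\nabla_tV=\partial_2V_t+\partial_1V_{t+1}$.

Fix constants $0<\lambda\le L$ and $\Gamma\ge d$, and put $\kappa=L/\lambda$. Each result uses some of
the following assumptions.
\begin{itemize}
\item[(S-1)] Each $V_t$ is $C^2$, and $\|\nabla^2V_t\|\le L$ in operator norm.
\item[(S-2)] $\phi$ satisfies the log-Sobolev inequality with constant $\lambda$: for all $\mu$,
$\KL(\mu\|\phi)\le\frac1{2\lambda}\int|\nabla\log\frac{\dd\mu}{\dd\phi}|^2\dd\mu$.
\item[(S-3)] $\int\exp(|\nabla V_t|^2/(4L))\,\dd\phi\le e^\Gamma$ for all $t$.
\item[(S-4)] $\nabla^2V\succeq\lambda\Id$, and a trajectory $x^\circ$ is given with
$|\nabla V_t(x^\circ)|^2\le L\Gamma$ for all $t$.
\item[(S-5)] Each $V_t$ is $C^4$, with $|\nabla\Delta_iV_t|\le L^{3/2}\sqrt d$ and
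$|\Delta_i\Delta_jV_t|\le L^2d$ for $i,j\in\{1,2\}$.
\end{itemize}
Assumption (S-1) gives $\|\nabla^2V\|\le2L$, and (S-4) implies (S-2) by the Bakry--\'Emery criterion.
As an example, let $X_1\sim\Nor(0,\Id)$ and $X_t\sim\Nor(AX_{t-1},\Id)$ with $\|A\|<1$, and observe each
coordinate through a binary logistic response. For all $n$, $d$ and all data, (S-1), (S-4) and (S-5) hold
with $L=3$, $\lambda=(1-\|A\|)^2$, $x^\circ=0$ and $\Gamma=d$. This model is not strongly mixing.

Assumption (S-3) is automatic for a well-specified model.

\begin{proposition}\label{prop:data}
Suppose that $\log m_t$ and $\log g_t$ are $C^2$ in the state variables, with Hessians of norm at most
$L/2$, and that $y_{1:n}$ is drawn from the model. Then \textup{(S-3)} holds with
$\Gamma=d+\log(n/\epsilon)$, with probability at least $1-\epsilon$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:additional}.
\end{proof}

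\subsection{Particle Gibbs}

Let $\delta>0$ be a step size and let $\iota\in\{0,1\}$ indicate whether gradients are used. Given the
current trajectory $x$, draw $U\sim\Nor(x-\iota\delta\nabla V(x),\delta\Id)$. Write
$q_u=\Nor(u,\delta\Id)$. If $x\sim\phi$, expanding the square shows that the law of $x$ given $U=u$ is
$\phi_u(\dd x)\propto\exp\{\sum_t\psi_t^u(x)\}\,q_u(\dd x)$, where
\begin{equation}\label{eq:psi}
\psi^u_t(x)=-V_t+\iota\Big\{(x-u)_{t-1:t}\cdot\nabla V_t-\frac\delta2|\nabla V_t|^2
-\delta\,\partial_1V_t\cdot\partial_2V_{t-1}\Big\}.
\end{equation}
All functions on the right are evaluated at $x$, so $\psi_t^u$ depends on $x_{t-2:t}$ only.

\begin{algorithm}[one sweep, from $x$ to $x'$]\label{alg}
Let $\eta_t,\zeta^i_t$ be independent standard Gaussian vectors in $\R^d$.
\begin{enumerate}
\item For all $t$, set $u_t=x_t-\iota\delta\nabla_tV(x)+\sqrt\delta\,\eta_t$. Set $z^1_t=x_t$ (the
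\emph{reference}) and $z^i_t=u_t+\sqrt\delta\,\zeta^i_t$ for $2\le i\le N$ (the \emph{fresh} particles).
\item Start with the paths $z^{(i)}_{1:1}=z_1^i$. For $t=2,\dots,n$, set $A^1_t=1$ and draw
$A^2_t,\dots,A^N_t$ independently, with the probability of $j$ proportional to
$\exp\psi^u_{t-1}(z^{(j)}_{1:t-1})$. Set $z^{(i)}_{1:t}=(z^{(A^i_t)}_{1:t-1},z^i_t)$.
\item For $t=n,\dots,1$, draw $K_t$, with the probability of $j$ proportional to
\[
\exp\big\{(\psi^u_t+\psi^u_{t+1}+\psi^u_{t+2})(z^{(j)}_{1:t},x'_{t+1:n})\big\},
\]
and set $x'_t=z_t^{K_t}$.
\end{enumerate}
\end{algorithm}

Let $P$ be the resulting Markov kernel. For $\iota=0$ this is the random-walk conditional sequential
Monte Carlo sampler of \citet{FT} with backward sampling. For $\iota=1$ it is the Particle-aMALA+
sampler of \citet{CF}. In both cases $K_n$ is an ordinary draw, without a forced move.

We use the validity of backward sampling in the following form (\citealp{Wh}; \citealp[Chapter~5]{LiS}).
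Let the fresh particles at time $t$ be independent draws from a law $q_t$, and let the $\psi_t(x_{t-2:t})$
be real functions for which $\exp\{\sum_t\psi_t\}\bigotimes_tq_t$ has finite mass. Then steps 2--3 leave
the normalisation of this measure invariant. In particular $\phi P=\phi$.

\section{Main Results: Convergence of the Local Samplers}\label{sec:main}

\subsection{Preliminaries, notation, and definitions}

The letters $c$ and $C$ denote positive universal constants that may change from line to line, and the
constants in $O(\cdot)$ are universal. We write $\mu_J$ for the marginal of $\mu$ on the times
$J\subset I$, and $\|Y\|_p=(\E|Y|^p)^{1/p}$. Three known facts will be used.

First, if $\nu$ satisfies the log-Sobolev inequality with constant $\lambda$, then
\citep[proof of Theorem~3]{CCSW}
\begin{equation}\label{eq:heat}
\KL\big(\mu*\Nor(0,\delta\Id)\,\|\,\nu*\Nor(0,\delta\Id)\big)\le\KL(\mu\|\nu)/(1+\lambda\delta).
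\end{equation}
Second, for an integrable $C^1$ function $F$ of a standard Gaussian vector and $p\ge2$
\citep[Theorem~2.2]{Pis},
\begin{equation}\label{eq:pisier}
\E e^{F-\E F}\le\E e^{2|\nabla F|^2},\qquad \|F-\E F\|_p\le C\sqrt p\,\|\nabla F\|_p .
\end{equation}
Third, let a random variable have law $\nu$, and law $\nu'$ given an event of probability $1-p$. Then for
any $\rho$,
\begin{equation}\label{eq:cond}
(1-p)\KL(\nu'\|\rho)\le\KL(\nu\|\rho)+2\sqrt p .
\end{equation}
Indeed, the average of the two conditional relative entropies exceeds $\KL(\nu\|\rho)$ by the mutual
information between the variable and the event. This is at most the binary entropy of $p$, hence at
most $2\sqrt p$.

\subsection{Convergence from a cold start}

\begin{theorem}\label{thm:cold}
There are universal constants $c,C$ such that the following holds. Assume \textup{(S-1)} and
\textup{(S-4)}, and also \textup{(S-5)} if $\iota=1$. Let $N\ge2$, let $J\subset I$ be an interval, and
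let $\epsilon\in(0,1/2)$ and $\ell\ge C\log(|J|N\kappa\Gamma/\epsilon)$. Put
\[
D_0=\kappa^5(\Gamma+\ell)\,\ell^4,\qquad D_1=\kappa^{5/2}(\Gamma+\ell)^{1/2}\,\ell,\qquad
\delta=\frac{c}{LD_\iota},\qquad k=\lceil C\kappa D_\iota\ell\rceil .
\]
Then, starting from $\mu=\Nor(x^\circ,L^{-1}\Id)$,
\[
\|(\mu P^k)_J-\phi_J\|_{\TV}\le\epsilon .
\]
\end{theorem}
\begin{proof}
See Appendices~\ref{app:cold} and~\ref{app:local}.
\end{proof}

Neither $\delta$ nor $k$ involves $n$. For fixed $N$, $\kappa$ and $|J|$ and for $\Gamma=O(d)$, the case
$\iota=0$ gives the complexity conjectured by \citet{FT}, up to logarithmic factors in $d$. With $J=I$,
the theorem gives an approximate draw of the whole trajectory from $\tilde O(nd)$ evaluations of the
functions $V_t$, or from $\tilde O(n\sqrt d)$ evaluations of these functions and their gradients.

\subsection{Sharp rates from a warm start}

The next result needs neither convexity nor higher derivatives.

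\begin{theorem}\label{thm:warm}
There are universal constants $c,C$ such that the following holds. Assume \textup{(S-1)--(S-3)}. Let
$N\ge2$, $\mu\le M\phi$, $\epsilon\in(0,1/2)$ and $\ell\ge C\log(nNM\kappa\Gamma/\epsilon)$. Put
\[
D_0=(\Gamma+\ell)\,\ell,\qquad D_1=(d^{1/2}+\Gamma^{1/3})\,\ell,\qquad\delta=\frac c{LD_\iota}.
\]
Then $\|\mu P^k-\phi\|_{\TV}\le\epsilon$ for all $k\ge C\kappa D_\iota\ell$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:warm}.
\end{proof}

Up to logarithms, no choice of step size improves on this, even with polynomially many particles.

\begin{proposition}\label{prop:lower}
Let $n\ge1$, $N\ge2$, $\kappa\ge1$ and $\ell=\log(N\kappa d)$, and suppose $d\ge128\ell$. There are a
Gaussian model satisfying \textup{(S-1)--(S-5)} with $\Gamma=d$ and a law $\mu\le2\phi$ such that, for
every $\delta>0$,
\[
\|\mu P^k-\phi\|_{\TV}\le1/10\quad\Longrightarrow\quad k\ge c\,\kappa\,d^{1/(1+\iota)}/\ell^2 .
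\]
\end{proposition}
\begin{proof}
See Appendix~\ref{app:additional}.
\end{proof}

\begin{remark}
The proof shows that the step size $d^{-1/3}$, which is familiar from MALA and is used in the scaling
experiment of \citet{CF}, is asymptotically too large for Particle-aMALA+. In the other direction, the
powers of $\kappa$ in Theorem~\ref{thm:cold} are not expected to be sharp. Convexity and the smaller step
size are used there to keep the local gradients bounded during burn-in, and convexity is used again to
pass from $I$ to $J$. We have no cold-start bound under (S-1)--(S-3) alone.
\end{remark}

\section{Proof of the Contraction of the Particle Gibbs Sampler}\label{sec:entropy}

From now on $\theta=1/100$. We first treat steps 2--3 of Algorithm~\ref{alg} with bounded potentials,
and then restore the auxiliary variable and remove the bound.

\subsection{Bounded potentials}\label{sec:bounded}

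In this subsection $q=\bigotimes_tq_t$ is any product probability measure, the $\psi_t(x_{t-2:t})$ are
any functions with $|\psi_t|\le\theta$, and $\rho\propto\exp\{\sum_t\psi_t\}\,q$. Let $Q$ be the
$\rho$-invariant kernel given by steps 2--3, with fresh particles drawn from the $q_t$.

A \emph{draw at level $t$} is one of the at most $N$ draws $A^2_{t+1},\dots,A^N_{t+1},K_t$ that choose
among the particles at time $t$. All its log-weights lie in $[-3\theta,3\theta]$, so it can be
implemented by rejection. Give each draw its own independent sequence of pairs
$(\mathsf i_j,\mathsf e_j)_{j\ge1}$, uniform on $\{1,\dots,N\}\times(0,1)$, and return $\mathsf i_j$ for
the first $j$ such that
\begin{equation}\label{eq:reject}
\mathsf e_j\le\exp(\text{log-weight of }\mathsf i_j-3\theta).
\end{equation}
Put $a=e^{-6\theta}$ and $S=\min\{j:\mathsf e_j\le a\}$, and call $\mathsf i_1,\dots,\mathsf i_S$ the
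\emph{candidates} of the draw. The outcome is a candidate, and it is determined by the log-weights of the
first $S-1$ candidates. The list of candidates does not depend on the trajectory.

\begin{lemma}\label{lem:erase}
Let $\omega$ consist of the fresh particles and all the rejection variables. There is a set
$O=O(\omega)\subset I$ with $\Prb(t\in O)\ge e^{-7}$ for all $t$, such that the output of $Q$ from $x$ is
a function of $(\omega,x_{I\setminus O})$.
\end{lemma}
\begin{proof}
Call level $t$ \emph{untouched} if the index $1$ is not a candidate of any draw at that level. One draw
avoids it with probability
\[
\sum_{j\ge1}a(1-a)^{j-1}(1-1/N)^j=\Big(1+\frac1{a(N-1)}\Big)^{-1}.
\]
Levels are therefore untouched independently, each with probability at least
$\exp\{-N/(a(N-1))\}\ge e^{-2/a}$. Let $O$ be the set of $t$ for which all levels in $\{t,t+1,t+2\}\cap I$
are untouched. Then $\Prb(t\in O)\ge e^{-6/a}\ge e^{-7}$.

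The log-weight of a candidate at level $s$ depends only on the last three entries of its path and on
$x'_{s+1:s+2}$. Fix $t\in O$. Since level $t$ is untouched, $x'_t$ is fresh. A candidate at a level
$s\in\{t,t+1,t+2\}$ is fresh. If $s>t$, its ancestor is the outcome of a draw at level $s-1$, and so is
fresh too. Repeating this shows that the entry of its path at time $t$ is fresh. Hence $x_t$ enters no
log-weight of a candidate, nor the output. By induction over the draws, changing $x_O$ changes no outcome.
\end{proof}

\begin{lemma}\label{lem:shearer}
Let $O\subset I$ be random, with $\Prb(t\in O)\ge p_0$ for all $t$. Then for every $\nu$,
\[
\E\,\KL(\nu_{I\setminus O}\|\rho_{I\setminus O})\le(1-p_0/9)\,\KL(\nu\|\rho).
\]
\end{lemma}
\begin{proof}
Assume that $H=\KL(\nu\|\rho)$ is finite. Write $y=x_{t+1:t+2}$. Under $\rho$, the law of $x_t$ given all
other states depends only on $(x_{<t},y)$. Denote it by $\rho_t(\cdot\,|\,x_{<t},y)$, and define
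\begin{gather*}
\rho^\nu_t(\cdot\,|\,x_{<t})=\int\rho_t(\cdot\,|\,x_{<t},y)\,\nu(\dd y\,|\,x_{<t}),\\
H_t=\E_\nu\KL\big(\nu(x_t|x_{<t})\,\|\,\rho(x_t|x_{<t})\big),\qquad
H'_t=\E_\nu\KL\big(\nu(x_t|x_{<t})\,\|\,\rho^\nu_t(x_t|x_{<t})\big).
\end{gather*}
The chain rule gives $H=\sum_tH_t$.

Let $T\subset I$ lie in one residue class modulo $3$. Apply the chain rule by revealing first
$x_{I\setminus T}$, and then the states in $T$ from left to right. When $t\in T$ is revealed, the
conditioning includes $x_{<t}$ and $y$, so the conditional law under $\rho$ is
$\rho_t(\cdot\,|\,x_{<t},y)$. Average over all conditioning variables other than $x_{<t}$. By joint
convexity of relative entropy, the term for $t$ is at least $H'_t$. Thus
$\KL(\nu_{I\setminus T}\|\rho_{I\setminus T})\le H-\sum_{t\in T}H'_t$. Take for $T$ the intersections of
$O$ with the three classes, use data processing, and average:
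\begin{equation}\label{eq:sh1}
\E\,\KL(\nu_{I\setminus O}\|\rho_{I\setminus O})\le H-\frac{p_0}3\sum_tH'_t .
\end{equation}

It remains to compare $H'_t$ with $H_t$. For fixed $x_{\le t}$, the ratio
$\rho_t(x_t|x_{<t},y)/\rho(x_t|x_{<t})$ varies with $y$ by a factor of at most $e^{8\theta}$, and has mean
one under $\rho(\dd y|x_{<t})$. Its oscillation in $y$ is therefore at most $e^{8\theta}-1\le1/10$. Hence
\[
\Big|\frac{\rho_t^\nu(x_t|x_{<t})}{\rho(x_t|x_{<t})}-1\Big|
\le\frac1{10}\,\|\nu(\dd y|x_{<t})-\rho(\dd y|x_{<t})\|_{\TV}.
\]
For any three laws, the variational formula for relative entropy gives
\[
\KL(\pi_1\|\pi_3)=\KL(\pi_1\|\pi_2)+\pi_1\Big(\log\frac{\dd\pi_2}{\dd\pi_3}\Big)
\le2\KL(\pi_1\|\pi_2)+\chi^2(\pi_2\|\pi_3).
\]
Together with Pinsker's inequality this yields $H_t\le2H'_t+(H_t+H_{t+1}+H_{t+2})/200$. Summing over $t$
gives $H\le3\sum_tH'_t$, and \eqref{eq:sh1} completes the proof.
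\end{proof}

The variable $\omega$ is independent of $x$, and $\rho Q=\rho$. The two lemmas and the data processing
inequality therefore give
\begin{equation}\label{eq:inner}
\KL(\nu Q\|\rho)\le(1-c_0)\,\KL(\nu\|\rho),\qquad c_0=e^{-7}/9 .
\end{equation}

\subsection{The full sweep}

Fix $\ell\ge4$ such that $\beta:=ne^{-\ell}\le1/4$. Centre the potentials \eqref{eq:psi} by setting
$\bar\psi^u_t=\psi^u_t-q_u(\psi^u_t)$, which does not change the algorithm. Call $u$ \emph{regular} if
\[
q_u\big(e^{3|\bar\psi^u_t|}\,\one\{|\bar\psi^u_t|>\theta\}\big)\le e^{-\ell}\quad\text{for all }t .
\]
Let $\Theta_t$ be the maximum of $|\bar\psi_t^u|$ over the at most $N^3$ \emph{triples} formed by one
particle at each of the times $t-2,t-1,t$. A sweep \emph{succeeds} if $u$ is regular and
$\Theta_t\le\theta$ for all $t$, and \emph{fails} otherwise. This is decided in step 1.

\begin{theorem}\label{thm:general}
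Assume \textup{(S-1)}, \textup{(S-2)} and $\delta\le1/(2L)$. Start the chain from $\mu$, and let $p$ be
the probability that at least one of the first $k$ sweeps fails. Then
\[
\|\mu P^k-\phi\|_{\TV}\le p+\Big\{e^{-c_0\lambda\delta k/5}\,\KL(\mu\|\phi)+k(4\sqrt p+6\beta)\Big\}^{1/2}.
\]
\end{theorem}

Let $\tilde\psi^u_t$ be $\bar\psi^u_t$ clipped to $[-\theta,\theta]$. Let $\rho_u$ and $Q_u$ be the
measure and kernel of Section~\ref{sec:bounded} for $q_u$ and these clipped potentials. Put
$\mathcal G_u=\{x:|\bar\psi^u_t(x)|\le\theta\text{ for all }t\}$. At most five potentials involve
$x_{t-2:t}$, and $e^{10\theta}\le2$. Hence
\begin{equation}\label{eq:window}
\text{under $\rho_u$, the law of $x_{t-2:t}$ given the other states has density at most $2$ relative to $q_u$.}
\end{equation}

\begin{lemma}\label{lem:norm}
If $u$ is regular, then $\rho_u(\mathcal G_u)\ge1-2\beta$, and $|\log(\dd\phi_u/\dd\rho_u)|\le3\beta$ on
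$\mathcal G_u$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:window} and a union bound. On $\mathcal G_u$ we have
$\dd\phi_u/\dd\rho_u=1/Z$, where $Z=\rho_u(\exp\sum_t(\bar\psi^u_t-\tilde\psi^u_t))$. Clearly
$Z\ge\rho_u(\mathcal G_u)\ge e^{-3\beta}$. Also $Z\le\rho_u(\prod_tF_t)$ with
$F_t=\exp(|\bar\psi^u_t|\one\{|\bar\psi^u_t|>\theta\})$. By \eqref{eq:window}, the conditional mean of
$F_t^3$ given the states outside $\{t-2,t-1,t\}$ is at most $1+2e^{-\ell}$. These windows are disjoint
within each residue class modulo $3$. H\"older's inequality over the three classes and successive
conditioning give $Z\le(1+2e^{-\ell})^{n/3}\le e^\beta$.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:general})]
We may assume $p<1$. Consider first one sweep from an arbitrary law $\mu$, and put $H=\KL(\mu\|\phi)$.
Let $\nu$ and $\Pi$ be the laws of $(X,U)$ when $X\sim\mu$ and $X\sim\phi$, so that $\KL(\nu\|\Pi)=H$.
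The map $x\mapsto x-\iota\delta\nabla V(x)$ is $2$-Lipschitz, so the image of $\phi$ satisfies the
log-Sobolev inequality with constant $\lambda/4$. By \eqref{eq:heat} and data processing, the marginals
of $U$ satisfy $\KL(\nu_U\|\Pi_U)\le H/(1+\lambda\delta/4)$. Put
$\tilde\Pi(\dd x,\dd u)=\Pi_U(\dd u)\rho_u(\dd x)$.

Let $\mathcal E$ be the event that $U$ is regular and $X\in\mathcal G_U$. It contains the event of
success. Let $1-p_1=\Prb(\mathcal E)$, and let $1-p_2$ be the probability of success given $\mathcal E$.
If $\nu^1$ is the law of $(X,U)$ given $\mathcal E$, then \eqref{eq:cond} and Lemma~\ref{lem:norm} give
\begin{align*}
(1-p_1)\KL(\nu^1\|\tilde\Pi)&\le H+2\sqrt{p_1}+3\beta,\\
(1-p_1)\KL(\nu_U^1\|\Pi_U)&\le H/(1+\lambda\delta/4)+2\sqrt{p_1}.
\end{align*}
Let $\nu^2$ be the law of $(X',U)$ obtained from $\nu^1$ by applying $Q_U$. By \eqref{eq:inner} and the
chain rule,
\[
\KL(\nu^2\|\tilde\Pi)\le(1-c_0)\KL(\nu^1\|\tilde\Pi)+c_0\KL(\nu^1_U\|\Pi_U).
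\]
On success no potential is clipped, and $X'\in\mathcal G_U$. So the law $\nu^3$ of $(X',U)$ given success
is the same for the clipped and the true algorithms. Using \eqref{eq:cond} and Lemma~\ref{lem:norm} again,
\[
(1-p_2)\KL(\nu^3\|\Pi)\le\KL(\nu^2\|\tilde\Pi)+2\sqrt{p_2}+3\beta .
\]
Put $\gamma=c_0\lambda\delta/5\le c_0\lambda\delta/(4+\lambda\delta)$. These inequalities combine to
\begin{equation}\label{eq:onestep}
(1-p_1)(1-p_2)\,\KL(\nu^3_{X'}\|\phi)\le(1-\gamma)H+2\sqrt{p_1}+2\sqrt{p_2}+6\beta .
\end{equation}

Now let $s_j$ be the probability that the first $j$ sweeps succeed, and let $\mu^j$ be the law of the
$j$th iterate given this event. Apply \eqref{eq:onestep} to $\mu^{j-1}$ for $j\le k$. Here
$(1-p_1)(1-p_2)=s_j/s_{j-1}\ge1-p$, so $p_1,p_2\le p$. Therefore
\[
s_j\KL(\mu^j\|\phi)\le(1-\gamma)\,s_{j-1}\KL(\mu^{j-1}\|\phi)+4\sqrt p+6\beta .
\]
Iterate this, and apply Pinsker's inequality in
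$\|\mu P^k-\phi\|_{\TV}\le p+s_k\|\mu^k-\phi\|_{\TV}$.
\end{proof}

\appendix
\section{Proofs of the Main Theorems}

Throughout, $\tau=L\delta\le1/2$ and $\Lambda=\Gamma+\ell$.

\begin{lemma}\label{lem:regular}
Assume \textup{(S-1)} and $\max_t|\nabla V_t(u)|\le G$. There is a universal $c_1>0$ such that $u$ is
regular whenever $\tau\ell$, $\tau^2d\ell$ and $\tau^{2\iota}\delta G^2\ell$ are all at most $c_1$.
\end{lemma}
\begin{proof}
Put $\xi=(x-u)_{t-2:t}$. The gradient in $x$ of $-V_t+(x-u)_{t-1:t}\cdot\nabla V_t$ is
$\nabla^2V_t\,(x-u)_{t-1:t}$. Also $|\nabla V_t(x)|$ and $|\nabla V_{t-1}(x)|$ are at most $G+L|\xi|$. So
\eqref{eq:psi} gives $|\nabla\psi_t^u|\le3\tau^\iota G+4L|\xi|$ for both values of $\iota$. Under $q_u$,
the vector $\xi/\sqrt\delta$ is standard Gaussian in at most $3d$ dimensions. Let $v=3+2\ell/\theta$. If
$c_1$ is small, then $v\tau$ is small, and \eqref{eq:pisier} gives
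\[
q_u(e^{\pm v\bar\psi^u_t})\le\exp\{Cv^2(\tau^{2\iota}\delta G^2+\tau^2d)\}\le e^{\ell}/2 .
\]
Hence
$q_u(e^{3|\bar\psi^u_t|}\one\{|\bar\psi^u_t|>\theta\})\le e^{-2\ell}q_u(e^{v|\bar\psi^u_t|})\le e^{-\ell}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:warm}}\label{app:warm}

Consider a sweep from $X\sim\phi$. By (S-3) and a Gaussian tail bound, with probability at least
$1-2\beta$ we have $|\nabla V_t(X)|^2\le4L\Lambda$ and $|\eta_t|^2\le C\Lambda$ for all $t$. On this event
(S-1) gives $|\nabla V_t(U)|^2\le CL\Lambda$. The hypotheses of Lemma~\ref{lem:regular} then hold for
small $c$, because $\tau\Lambda\ell=c$ when $\iota=0$, while $\tau\ell\sqrt d\le c$ and
$\tau^3\Lambda\ell\le2c^3$ when $\iota=1$. So $U$ is regular with probability at least $1-2\beta$.

Given a regular value $u$, we have $X\sim\phi_u$. By Lemma~\ref{lem:norm},
$\phi_u(\mathcal G_u)\ge1-5\beta$, and $\phi_u\le3\rho_u$ on $\mathcal G_u$. If the reference is drawn from
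$\rho_u$, then by \eqref{eq:window} every triple has density at most $2$ relative to $q_u$, and so
violates $|\bar\psi_t^u|\le\theta$ with probability at most $2e^{-\ell}$. A stationary sweep thus fails
with probability at most $7\beta+6N^3\beta\le7N^3\beta$.

Since $\mu P^j\le M\phi$ for all $j$, Theorem~\ref{thm:general} applies with $p\le7kMN^3\beta$ and
$\KL(\mu\|\phi)\le\log M\le\ell$. Take $k=\lceil C\kappa D_\iota\ell\rceil$ with $C$ large enough that
$c_0\lambda\delta k/5\ge\ell$. The bound is then $e^{-\ell/4}$ times a fixed polynomial in
$n,N,M,\kappa,\Gamma,\ell$ and $C$. This is at most $\epsilon$ for large $C$, by the assumption on $\ell$.
The distance to $\phi$ does not increase with $k$. \qed

\subsection{Proof of Theorem~\ref{thm:cold} for the whole trajectory}\label{app:cold}

Here we take $\mu$ and $\delta$ as in Theorem~\ref{thm:cold}, and assume only that $\ell\ge4$,
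$\ell\ge3\log N$ and $\beta\le1/4$. We show that, for every $k$,
\begin{equation}\label{eq:pcold}
\Prb(\text{one of the first $k$ sweeps fails})\le3k\beta .
\end{equation}
We have $|\nabla\log(\mu/\phi)(x)|\le3L|x-x^\circ|+|\nabla V(x^\circ)|$, so (S-2) gives
$\KL(\mu\|\phi)\le Cn\kappa\Gamma$. Theorem~\ref{thm:general} then proves the case $J=I$, as in
Appendix~\ref{app:warm}.

Let $C_1\ge1$ be a constant to be fixed below, and put $h=(1-1/N)\delta$ and
\[
r^2=C_1\kappa^{5/2}\Lambda\ell/L,\qquad G=3Lr,\qquad
\mathcal B=\{x:\max_t|x_t-x^\circ_t|\le r\}.
\]
On $\mathcal B$ we have $|\nabla V_t|\le G$. The constant $c$ in $\delta$ is chosen small in terms of
$C_1$. For both samplers we then have
\begin{equation}\label{eq:small}
\delta G^2\le\sqrt\Lambda,\qquad\tau\sqrt\Lambda\,\ell\le c,\qquad\tau\kappa\le c .
\end{equation}
The constants $C$ in this subsection do not depend on $C_1$.

\begin{lemma}\label{lem:sweep}
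For a sweep from $x\in\mathcal B$ to $X'$, and every $t$:
\begin{enumerate}
\item[\textup{(i)}] $\|X'_t-x_t\|_\ell\le C\sqrt{\delta\Lambda}$;
\item[\textup{(ii)}] the sweep fails with probability at most $2\beta$;
\item[\textup{(iii)}] $|\E(X'_t-x_t)+h\nabla_tV(x)|\le h\sqrt{L\Lambda\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y^i_t=z^i_t-x_t$. The $L^\ell$ norm of a maximum of $N^3$ variables is at most $e$ times the largest
of their norms. So, by \eqref{eq:small}, for any unit vector $v$,
\begin{equation}\label{eq:y}
\big\|\max_i|y^i_t|\big\|_\ell\le C\sqrt{\delta\Lambda},\qquad
\big\|\max_i|v\cdot y^i_t|\big\|_\ell\le C(\iota\delta G+\sqrt{\delta\ell}).
\end{equation}
This proves (i).

\emph{Proof of (ii).} With probability at least $1-\beta$, all $|\eta_t|^2\le C\Lambda$, and hence all
$|\nabla V_t(U)|\le CG$. Lemma~\ref{lem:regular} then shows that $U$ is regular. This uses
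\eqref{eq:small}, and for $\iota=0$ also $\delta G^2\ell\le9C_1c$. By Markov's inequality it remains to
show that $\|\Theta_t\|_\ell\le\theta/e$.

Suppose that some function $f(U)$ satisfies $\|\psi^U_t(z)-f(U)\|_\ell\le\vartheta$ for every triple $z$.
Conditional Jensen for a triple of fresh particles gives $\|q_U(\psi_t^U)-f(U)\|_\ell\le\vartheta$, so
$\|\Theta_t\|_\ell\le2e\vartheta$. For $\iota=0$ take $f=-V_t(x)$. Taylor's formula and \eqref{eq:y} give
$\vartheta\le C(G\sqrt{\delta\ell}+\tau\Lambda)$, which is as small as required.

For $\iota=1$, fix a triple $z$ and write $\psi^U_t(z)+V_t(U)=B-\delta T(z)$, where
\[
B=V_t(U)-V_t(z)-(U-z)\cdot\nabla V_t(z),\qquad
T=\tfrac12|\nabla V_t|^2+\partial_1V_t\cdot\partial_2V_{t-1}.
\]
Vectors in $B$ are restricted to the times $t-1,t$. The gradients of $B$ in $U$ and in $z$ have norm at
most $L|U-z|$, and $|\nabla T(z)|\le3L(G+L|z-x|)$. So the gradient of $B-\delta T$ in the Gaussian
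variables $(\eta,\zeta)$ has $L^\ell$ norm at most
$C\sqrt\delta\,(L\sqrt{\delta\Lambda}+\tau G)\le C\tau\sqrt\Lambda$. By \eqref{eq:pisier}, $B-\delta T$ is
within $C\tau\sqrt{\Lambda\ell}$ of its mean in $L^\ell$.

We claim that this mean hardly depends on the triple. Let $\bar u=\E U$ and $\bar z=\E z$. Both are within
$C\delta G$ of $x$ at the times concerned. Let $\Delta=\Delta_1+\Delta_2$, and let $\Delta_*$ be the sum of
the $\Delta_i$ over those arguments of $V_t$ in which $z$ is fresh. The covariance of $U$ is $\delta\Id$,
and that of a fresh particle is $2\delta\Id$. The heat equation and (S-5) give
\begin{align*}
\E V_t(U)&=V_t(\bar u)+\tfrac\delta2\Delta V_t(\bar u)+O(\tau^2d),&
\E V_t(z)&=V_t(\bar z)+\delta\Delta_*V_t(\bar z)+O(\tau^2d),\\
\delta\,\E\Delta_*V_t(z)&=\delta\Delta_*V_t(\bar z)+O(\tau^2d),&
|\E\nabla V_t(z)-\nabla V_t(\bar z)|&\le C\delta L^{3/2}\sqrt d .
\end{align*}
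At a time where $z$ is the reference, $U$ is independent of $z$. At a time where $z$ is fresh,
$U-z=-\sqrt\delta\,\zeta$. Gaussian integration by parts therefore gives
\[
\E[(U-z)\cdot\nabla V_t(z)]=(\bar u-\bar z)\cdot\E\nabla V_t(z)-\delta\,\E\Delta_*V_t(z).
\]
The terms in $\Delta_*$ cancel in $\E B$. Moreover
$V_t(\bar u)-V_t(\bar z)-(\bar u-\bar z)\cdot\nabla V_t(\bar z)=O(\tau\delta G^2)$, and
$\delta^2GL^{3/2}\sqrt d\le\tau\delta G^2+\tau^2d$. Hence
\[
\E B=\tfrac\delta2\Delta V_t(\bar u)+O(\tau\delta G^2+\tau^2d).
\]
Similarly, for $s\in\{t-1,t\}$, the vector $\nabla V_s(z)-\nabla V_s(x)$ has mean of norm
$O(\tau G+\delta L^{3/2}\sqrt d)$ and second moment $O(\tau^2G^2+L\tau d)$. Since $T$ is a quadratic form
in these gradients,
\[
\delta\,\E T(z)=\delta T(x)+O(\tau\delta G^2+\tau^2d).
\]
Both errors are $O(\tau\sqrt\Lambda)$ by \eqref{eq:small}. Taking
$f(U)=-V_t(U)+\frac\delta2\Delta V_t(\bar u)-\delta T(x)$, we conclude that
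\begin{equation}\label{eq:Theta}
\|\Theta_t\|_\ell\le C\tau\sqrt{\Lambda\ell}\le\theta/e\qquad(\iota=1).
\end{equation}

\emph{Proof of (iii).} Let $\pi^i$ be the probability that $K_t=i$, given all particles and all earlier
draws. Then $\E(X'_t-x_t)=\E\sum_i\pi^iy^i_t$.

For $\iota=1$ we have $\E N^{-1}\sum_iy_t^i=-h\nabla_tV(x)$ and
$\sum_i|\pi^i-1/N|\le C(\Theta_t+\Theta_{t+1}+\Theta_{t+2})$. By \eqref{eq:y}, \eqref{eq:Theta} and
Cauchy--Schwarz, the error in any direction is at most
$C\tau\sqrt{\Lambda\ell}\,(\delta G+\sqrt{\delta\ell})$. The ratio of this to $h\sqrt{L\Lambda\ell}$ is at
most $C(\sqrt{\tau\delta G^2}+\sqrt{\tau\ell})\le C\sqrt c$, which is at most $1$.

For $\iota=0$, up to a term that does not depend on $i$, the log-weight of $i$ is $l^i+R^i$, where
\[
l^i=-\nabla_tV(x)\cdot y^i_t-\partial_1V_t(x)\cdot y_{t-1}^{A^i_t},\qquad
|R^i|\le2L\max_{j,\;|s-t|\le1}|y^j_s|^2 .
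\]
The map from log-weights to probabilities has bounded first and second derivatives, from the maximum norm
to the sum norm. With $\bar l=N^{-1}\sum_il^i$, it follows that
\[
\sum_i\Big|\pi^i-\frac{1+l^i-\bar l}N\Big|\le C\big(\max_i|l^i|^2+\max_i|R^i|\big).
\]
The second terms of the $l^i$ are independent of the centred family $(y^i_t)_i$. The vectors
$z^i_t-u_t$, including the one with $i=1$, are independent $\Nor(0,\delta\Id)$, so the empirical
covariance of $(y^i_t)_i$ has mean $h\Id$. Therefore
\[
\E N^{-1}\sum_i(1+l^i-\bar l)\,y^i_t=-h\nabla_tV(x).
\]
By \eqref{eq:y} and H\"older's inequality, the error in any direction is at most
$C\sqrt{\delta\ell}\,(\delta G^2\ell+\tau\Lambda)\le C\sqrt{\delta\ell}\,\delta G^2\ell$. The ratio of this
to $h\sqrt{L\Lambda\ell}$ is at most $CC_1(\tau\kappa^5\Lambda\ell^4)^{1/2}=CC_1\sqrt c$, which is at most
$1$.
\end{proof}

We now show that the chain stays in $\mathcal B$. Put $\alpha=1/(2\sqrt\kappa)$. For positive weights
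$w_s$ whose consecutive ratios lie in $[e^{-\alpha},e^\alpha]$, let
$\langle x,y\rangle_w=\sum_sw_s^2\,x_s\cdot y_s$, with norm $|\cdot|_w$. Then
\begin{equation}\label{eq:weighted}
\langle x-y,\nabla V(x)-\nabla V(y)\rangle_w\ge\frac\lambda2|x-y|_w^2,\qquad
|\nabla V(x)-\nabla V(y)|_w\le4L|x-y|_w .
\end{equation}
To see this, note that $\nabla^2V$ is block tridiagonal, with off-diagonal blocks of norm at most $L$.
Conjugating it by the diagonal matrix of weights changes it by at most $2L(e^\alpha-1)\le2L$ in norm. Its
symmetric part changes by at most $2L(\cosh\alpha-1)\le\lambda/2$. Since $h\le\lambda/(32L^2)$, it follows
from \eqref{eq:weighted} that $x\mapsto x-h\nabla V(x)$ contracts $|\cdot|_w$ by the factor $1-h\lambda/4$.

We also use the following smoothness inequality \citep[cf.][]{Pin}. For random vectors in a Euclidean
space with $\E[\Xi\,|\,Y]=0$,
\begin{equation}\label{eq:smooth}
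\|Y+\Xi\|_\ell^2\le\|Y\|_\ell^2+(\ell-1)\|\Xi\|_\ell^2 .
\end{equation}
Indeed, $s\mapsto\|Y+s\Xi\|_\ell^2$ has derivative zero at $s=0$, and second derivative at most
$2(\ell-1)\|\Xi\|_\ell^2$ by H\"older's inequality.

Fix $t$ and take $w_s=e^{-\alpha|s-t|}$, so that $W=\sum_sw_s^2\le3\sqrt\kappa$. Let $X^j$ be the $j$th
iterate, and let $b_j$ be the $L^\ell$ norm of
$|X^j-x^\circ|_w\one\{X^0,\dots,X^{j-1}\in\mathcal B\}$. Then $b_0^2\le CW\Lambda/L$. When
$X^j\in\mathcal B$, Lemma~\ref{lem:sweep} and (S-4) give
\[
X^{j+1}-x^\circ=\{X^j-h\nabla V(X^j)\}-\{x^\circ-h\nabla V(x^\circ)\}+he^j+\Xi^j .
\]
Here $e^j$ is a function of $X^j$ with $\max_s|e^j_s|\le3\sqrt{L\Lambda\ell}$. Given the past, $\Xi^j$ is
centred and each $\Xi^j_s$ has $L^\ell$ norm at most $C\sqrt{\delta\Lambda}$. By \eqref{eq:smooth} and
Minkowski's inequality,
\begin{align*}
b_{j+1}^2&\le\big\{(1-h\lambda/4)\,b_j+3h\sqrt{WL\Lambda\ell}\big\}^2+C\ell W\delta\Lambda\\
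&\le(1-h\lambda/4)\,b_j^2+ChW\kappa\Lambda\ell .
\end{align*}
Hence $b_j^2\le C\kappa^{5/2}\Lambda\ell/L$ for all $j$. Fix $C_1$ so large that $b_j\le r/e$. By Markov's
inequality, the probability that the chain first leaves $\mathcal B$ at iterate $j$, and does so at time
$t$, is at most $e^{-\ell}$. A union bound over $t$ and $j<k$, together with Lemma~\ref{lem:sweep}(ii),
proves \eqref{eq:pcold}. \qed

\subsection{Proof of Theorem~\ref{thm:cold} for an interval}\label{app:local}

Put $R=k(2\lceil\ell\rceil+4)$, and let $J'$ be the set of times in $I$ within distance $R$ of $J$. Let
$\phi'$ be the conditional law of $X_{J'}$ given that $X=x^\circ$ outside $J'$. This is one of the block
conditionals of \citet{SLM}. We compare the sampler with the one that targets $\phi'$.

To write $\phi'$ in the form of Section~\ref{sec:model}, freeze the first argument of the first potential
at its value in $x^\circ$. If $s=\max J'<n$, append a dummy state $x_{s+1}$ with the potential
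$V_{s+1}(x_s,x^\circ_{s+1})+L|x_{s+1}-x_{s+1}^\circ|^2/2$. This \emph{short model} satisfies the same
assumptions with the same constants, and has length $n'\le|J|+2R+1$. Both $k$ and $n'$ are bounded by
polynomials in $|J|,\kappa,\Gamma,\ell$ and the constant $C$ of the theorem. So for large $C$,
Appendix~\ref{app:cold} applies to the short model with the same $\ell$, $\delta$ and $k$. Its $k$th
iterate is within $\epsilon/4$ of its target, and all its sweeps succeed with probability at least
$1-\epsilon/4$. It remains to compare the two chains and the two targets on $J$.

\emph{The chains.} Use the same initial values and the same Gaussian variables on $J'$. Suppose that the
chains agree on an interval $J''\subset J'$ before some sweep, and that this sweep succeeds for the short
model. Call level $t$ \emph{common} if its distance from $I\setminus J''$ is at least $4$. At a common
level, the centred potentials $\bar\psi_t,\bar\psi_{t+1},\bar\psi_{t+2}$ and the particles at which they
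can be evaluated are the same for both chains. These potentials are bounded by $\theta$ whatever the
ancestors are. We may therefore implement the draws at common levels by \eqref{eq:reject}, with the same
rejection variables for both chains. The other draws of the short chain also use \eqref{eq:reject}. The
other draws of the original chain, whose weights are not controlled, use independent randomness.

Evaluate $K_t$ recursively in the short chain. A draw needs the weights of at most $S-1$ candidates. Each
weight needs at most two ancestor draws, and a backward draw with $S>1$ also needs the backward draws at
the next two levels. So a draw calls at most $4(S-1)$ other draws, each at most two levels away, and
\[
\E[4(S-1)]=4(e^{6\theta}-1)\le1/4 .
\]
When a draw is called for the first time, its variable $S$ is independent of everything read so far. The
expected number of draws first called at depth $j$ is thus at most $4^{-j}$. If the recursion stays within
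common levels, it gives the same value of $K_t$ in both chains. Hence, except with probability
$n'e^{-\ell}$, the new trajectories agree at all times at distance at least $2\lceil\ell\rceil+4$ from
$I\setminus J''$. By the choice of $R$, the $k$th iterates agree on $J$ except with probability
$\epsilon/4+kn'e^{-\ell}\le\epsilon/2$.

\emph{The targets.} Take $w_s=e^{-\alpha\,\mathrm{dist}(s,J)}$, so that
$\sum_{s\notin J'}w_s^2\le C\sqrt\kappa\,e^{-2\alpha R}$. Let $Y$ be a stationary Langevin diffusion for
$\phi$, with drift $-\nabla V$ and diffusion coefficient $\sqrt2$. Let $Y'$ be a stationary Langevin
diffusion for $\phi'$, driven by the same Brownian motion on $J'$ and held at $x^\circ$ elsewhere. By
It\^o's formula and \eqref{eq:weighted}, the time derivative of $\E|Y-Y'|_w^2$ is at most
\[
-\frac\lambda2\,\E|Y-Y'|_w^2+\sum_{s\notin J'}w_s^2\Big(\frac2\lambda\,\E|\nabla_sV(Y')|^2+2d\Big).
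\]
Integration by parts gives $\E[(Y'-x^\circ)\cdot\nabla V(Y')]=|J'|d$. With (S-4) this yields
$\E|Y'-x^\circ|^2\le Cn'\kappa^2\Gamma/L$, and hence $\E|\nabla_sV(Y')|^2\le Cn'\kappa^2L\Gamma$. Letting
time tend to infinity, we obtain a coupling of $\phi$ and $\phi'$ with
\[
\E|Y-Y'|_w^2\le C\kappa^5n'\Gamma e^{-2\alpha R}/L .
\]
The two laws have the same conditional distribution of $X_J$ given the states adjacent to $J$, and it is
$\lambda$-strongly log-concave. Moving those states by a vector $b$ changes the gradient of its
log-density by at most $\sqrt2L|b|$. By the log-Sobolev and Pinsker inequalities, the conditional
distribution then moves by at most $L|b|/\sqrt\lambda$ in total variation. Since $\alpha R\ge\ell$,
\[
\|\phi_J-\phi'_J\|_{\TV}\le C\kappa^3\sqrt{n'\Gamma}\,e^{-\ell}\le\epsilon/4 .
\]
Adding the three errors proves the theorem. \qed

\section{Additional Proofs}\label{app:additional}

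\subsection{Proof of Proposition~\ref{prop:data}}

Take expectations under the joint law of states and observations. For $v=(v_1,v_2)\in\R^{2d}$, Taylor's
formula gives
\[
e^{-v\cdot\nabla V_t}\le e^{L|v|^2/2}\;
\frac{m_t(X_{t-1}+v_1,X_t+v_2)}{m_t(X_{t-1},X_t)}\;\frac{g_t(X_t+v_2,Y_t)}{g_t(X_t,Y_t)} .
\]
Integrating out $Y_t$ and then $X_t$ shows that $\E e^{-v\cdot\nabla V_t}\le e^{L|v|^2/2}$. Averaging over
$v\sim\Nor(0,\Id/(2L))$ gives $\E\exp(|\nabla V_t|^2/(4L))\le2^d$. The integral in (S-3) is the conditional
expectation of this variable given the observations. Markov's inequality and a union bound over $t$ finish
the proof. \qed

\subsection{Proof of Proposition~\ref{prop:lower}}

Take $V_t=\frac12(\lambda x_{t,1}^2+L\sum_{i\ge2}x_{t,i}^2)$ and $x^\circ=0$. The assumptions hold with
$\Gamma=d$. Each $\psi_t^u$ depends on $x_t$ only, so the state at time $1$ evolves by itself, and $K_1=i$
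with probability proportional to $\exp\psi_1^u(z_1^i)$. After a random relabelling of the particles, this
is a two-component Gibbs sampler that alternates between the state and the collection $(u_1,z_1^{1:N})$.
Its kernel is therefore a positive self-adjoint contraction on $L^2(\phi_{\{1\}})$.

Let $f(x)=\sin(\sqrt\lambda\,x_{1,1})$ and $\mu=(1+f)\phi$. Then $\phi(f)=0$ and $\phi(f^2)>0.43$. Put
$\mathcal D=\frac12\E(f(X')-f(X))^2$ for a stationary sweep. By positivity,
\[
2\|\mu P^k-\phi\|_{\TV}\ge\phi(fP^kf)\ge0.43-k\mathcal D .
\]
It suffices to show that $\mathcal D\le C\ell^2/(\kappa d^{1/(1+\iota)})$ for every $\tau=L\delta>0$.

If $\tau^{1+\iota}\le32\ell/d$, bound the jump by the largest displacement of a particle in the first
coordinate. This gives
\[
\mathcal D\le C\{\lambda\delta\log N+(\lambda\delta)^2\}\le C\tau\ell/\kappa,
\]
which is enough.

Otherwise, use $\mathcal D\le2\Prb(K_1\ne1)$. With the densities restricted to time $1$,
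\[
\Prb(K_1\ne1)\le N\,\E\exp\{\tfrac12\psi^U_1(z_1^2)-\tfrac12\psi_1^U(z_1^1)\}
=N\,\E\Big(\int\sqrt{\phi_U\,q_U}\Big)^2 .
\]
The last expectation factorises over the coordinates, and each factor is at most $1$. In a coordinate of
curvature $L$, put $e=1-\iota\tau$ and $v=\tau+e^2$. Then $U\sim\Nor(0,\delta v/\tau)$ and
$\phi_u=\Nor(eu/v,\delta/v)$, so the factor equals
\[
\frac{2\sqrt v}{1+v}\Big(1+\frac{(v-e)^2}{\tau(1+v)}\Big)^{-1/2}=
\begin{cases}
(1+\tau/2)^{-1/2},&\iota=0,\\
(1+(\tau^2+\tau^3)/4)^{-1/2},&\iota=1.
\end{cases}
\]
Hence
\[
\Prb(K_1\ne1)\le N(1+\tau^{1+\iota}/4)^{-(d-1)/2}\le N(1+8\ell/d)^{-(d-1)/2}\le Ne^{-2\ell},
\]
and $\mathcal D\le1/(\kappa d)$. \qed

\end{document}
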